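\documentclass[reqno]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathbb N}
\newcommand{\Leray}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\sE}{\mathsf E}
\newcommand{\sS}{\mathsf S}
\newcommand{\eps}{\varepsilon}
\newcommand{\dif}{\,\mathrm d}
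\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\begin{document}

\title[Continuous flows for stochastic 3D NSE]{Probabilistically strong solutions to stochastic 3D Navier--Stokes equations: continuous flows and energy balance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the three dimensional Navier--Stokes equations on the torus with an additive noise of trace class. First, we show that they generate infinitely many continuous random dynamical systems on the whole energy space. That is, analytically weak solutions can be selected so that they are adapted, form a perfect cocycle, and depend continuously in $L^2$ on time, the initial condition and the path of the noise. These solutions are probabilistically strong, strong Markov and Feller, however degenerate the noise. No such flow consists of Leray--Hopf solutions. Second, for initial conditions in $L^2$ we construct probabilistically strong solutions obeying a pathwise It\^o energy balance with truncated dissipation. Without noise, we obtain continuous semiflows on $L^2$ and, from every non-zero datum, solutions with continuous and strictly decreasing energy.
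\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Convex integration, brought to fluid dynamics by De~Lellis and Sz\'ekelyhidi \cite{DLS09}, has shown that the three dimensional Navier--Stokes equations do not determine their finite energy weak solutions. This was proved by Buckmaster and Vicol \cite{BV19}, and for every datum in $L^2$ by Burczak, Modena and Sz\'ekelyhidi \cite{BMS21}. Uniqueness fails even for Leray--Hopf solutions: see Albritton, Bru\'e and Colombo \cite{ABC22,ABC23} for the forced equations, and the preprints \cite{HWY25,HQSZ26} for the unforced equations on $\R^3$.

One may still try to select solutions so that the other features of a well-posed problem survive: the semigroup property, continuous dependence on the data and, when there is a noise, adaptedness. Markov selections of martingale solutions were obtained by Da~Prato and Debussche \cite{DD03} and by Flandoli and Romito \cite{FR08}. They are strong Feller if the noise is sufficiently non-degenerate, in topologies stronger than that of $H^{1/2}$ \cite{R10}. For transport noise, Cardona, Hofmanov\'a, Nilssen and Rana \cite{CHNR22} selected a measurable random dynamical system, and singled out its continuity as a major open question. As observed there and in \cite{HZZ23}, no selection continuous in the initial condition was known even for the deterministic equations.

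\subsection{Main results}

We consider on $\T^3$ the system
\begin{equation}\label{eq:sns}
\dif u+\dv(u\otimes u)\dif t+\nabla P\dif t=\Delta u\dif t+\dif B,\qquad \dv u=0,\qquad u(0)=u_0.
\end{equation}
The state space $H$ consists of the mean and divergence free fields in $L^2$, and $\|\cdot\|$ is its norm. The noise $B$ is a $GG^*$-Wiener process in $H$, where $G$ is any Hilbert--Schmidt operator, possibly zero.

Hofmanov\'a, Zhu and Zhu \cite[Theorem 1.1]{HZZ23} proved that every initial condition in $H$ gives rise to infinitely many global probabilistically strong solutions, with paths in $L^p_{\rm loc}([0,\infty);H)$ for $p<\infty$. For a different class of solutions, which are probabilistically weak, they proved non-uniqueness of almost sure Markov selections. Cheskidov, Zeng and Zhang \cite{CZZ24} then obtained probabilistically strong solutions in $C([0,\infty);H)$. In both works the strong solutions are built for one initial condition at a time, and no relation is established between solutions with different initial conditions.

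Our first result treats all initial conditions and all paths of the noise at once. Fix an arbitrary $\alpha\in(0,1/4)$. Let $\Omega_\alpha$ be the space of locally $\alpha$-H\"older paths $\omega:[0,\infty)\to H$ with $\omega(0)=0$, with the topology given by the H\"older seminorms $[\omega]_t$ on the intervals $[0,t]$. Put $\theta_s\omega=\omega(s+\cdot)-\omega(s)$. With $\cN(u)=\Leray\dv(u\otimes u)$, the pathwise form of \eqref{eq:sns} is the identity in $H^{-3}$
\begin{equation}\label{eq:ns}
u(t)=x+\int_0^t\big(\Delta u-\cN(u)\big)\dif s+\omega(t),\qquad t\ge0.
\end{equation}

\begin{definition}\label{d:flow}
A \emph{flow} is a map $\varphi:[0,\infty)\times H\times\Omega_\alpha\to H$ such that
\begin{enumerate}[label=(F\arabic*)]
\item $\varphi$ is jointly continuous, $H$ carrying its norm topology;
\item $\varphi(t,\cdot,\cdot)$ is measurable with respect to $\mathcal B(H)\otimes\sigma(\omega(s),s\le t)$ for every $t$;
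\item $\varphi(0,x,\omega)=x$ and $\varphi(s+t,x,\omega)=\varphi(t,\varphi(s,x,\omega),\theta_s\omega)$ for all $s,t,x,\omega$.
\end{enumerate}
It is a \emph{Navier--Stokes flow} if $\varphi(\cdot,x,\omega)$ solves \eqref{eq:ns} for all $x$ and $\omega$.
\end{definition}

\begin{theorem}\label{th:flow}
There exist Navier--Stokes flows $\varphi^j$, $j\in\N$, such that the set $\{\varphi^j(t,x,\omega):j\in\N\}$ is infinite for all $t>0$, $x\in H$ and $\omega\in\Omega_\alpha$. Each $\varphi=\varphi^j$ has the following properties.
\begin{enumerate}[label={\rm(\roman*)}]
\item There are $c,C>0$ such that for all $t,x,\omega$
\[
\|\varphi(t,x,\omega)\|\le C\Big(1+e^{-ct}\|x\|+\sum_{0\le i\le t}e^{-c(t-i)}[\theta_i\omega]_1\Big).
\]
\item For $t>0$ and $M>0$, the set $\{\varphi(t,x,\omega):\|x\|+[\omega]_t\le M\}$ is relatively compact in $H$.
\end{enumerate}
\end{theorem}

The flows do not depend on $G$. Theorem~\ref{th:precise} below says more: the flow of any finite dimensional Lipschitz perturbation of the Stokes system can be approximated in $H^{-1}$ by Navier--Stokes flows. Inserting a Brownian path, we find solutions which are probabilistically strong and Markov at the same time.

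\begin{corollary}\label{c:markov}
Let $\varphi$ be one of these flows and let $u_0$ be an $H$-valued initial condition independent of $B$. Then $u=\varphi(\cdot,u_0,B)$ is a probabilistically strong solution to \eqref{eq:sns} in $C([0,\infty);H)$, and
\[
\bE\|u(t)\|^p\le C_p\big(1+e^{-cpt}\bE\|u_0\|^p\big),\qquad t\geq0,\quad p\in[1,\infty).
\]
It is a strong Markov process, whose semigroup is Feller on $H$ and has an invariant probability measure. For every initial law, the flows $\varphi^j$ produce infinitely many distinct laws of solutions.
\end{corollary}

\begin{corollary}\label{c:det}
The deterministic Navier--Stokes system generates infinitely many jointly continuous semiflows of weak solutions on $H$.
\end{corollary}

One would like a flow made of Leray--Hopf solutions. The non-uniqueness theorem of \cite{ABC23} shows that there is none.

\begin{theorem}\label{th:leray}
No flow has the property that $\varphi(\cdot,x,\omega)$ is a Leray--Hopf solution with force $\dot\omega$ whenever $\dot\omega\in L^1_{\rm loc}([0,\infty);H)$.
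\end{theorem}

Our second construction concerns the energy. The strong solutions of \cite{HZZ23,CZZ24} are not shown to obey an energy inequality. Solutions with continuous decreasing energy were obtained in \cite{CZZ25} for data in $H^{1/2}$, the case of $L^2$ data being left open. For $L^2$ data, Gess and Lasarzik \cite{GL26} constructed probabilistically strong solutions with an energy inequality, but these are measure-valued. Let $\Pi_N$ be the projection onto the frequencies $|k|\le N$, let $C_G=\tr GG^*$, and put
\[
\cD_N(u)=\|\nabla\Pi_Nu\|^2+\|u-\Pi_Nu\|^2 .
\]
This quantity increases to $\|\nabla u\|^2$ as $N\to\infty$.

\begin{theorem}\label{th:energy}
Let $u_0$ be an $H$-valued initial condition independent of $B$. Suppose that $G\ne0$ or that $u_0\ne0$ a.s. For all $N\in\N$ and $\mu\in(0,1)$ there is a probabilistically strong solution $u\in C([0,\infty);H)$ to \eqref{eq:sns} such that a.s., for all $0\le s\le t$,
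\begin{equation}\label{eq:balance}
\|u(t)\|^2+2\mu\int_s^t\cD_N(u)\dif r=\|u(s)\|^2+2\int_s^t\langle u,\mathrm dB\rangle+C_G(t-s).
\end{equation}
Different values of $\mu$ give different solutions.
\end{theorem}

In particular, for fixed $N$ and $\mu$ a continuum of solutions satisfies \eqref{eq:balance} with ``$\le$''. For $G=0$ we get the following.

\begin{corollary}\label{c:decr}
For every non-zero $u_0\in H$ the deterministic Navier--Stokes system has a continuum of weak solutions in $C([0,\infty);H)$ whose energy is $C^1$ and strictly decreasing on $[0,\infty)$.
\end{corollary}

\begin{remark}
The case $\mu=1$, $N=\infty$ of \eqref{eq:balance} is not reached, and the existence of probabilistically strong Leray solutions \cite[p.~84]{F08} remains open. We also do not know whether one flow can satisfy both Theorem~\ref{th:flow} and \eqref{eq:balance}. We claim no $H^\gamma$ regularity with $\gamma>0$, so the Markov class differs from that of \cite{HZZ23}. On the other hand, if $u\in C([0,\infty);H)$ solves \eqref{eq:ns}, then $u$ minus the solution of the Stokes system with the same data lies in $C([0,\infty);W^{1/2,31/30})$, the space used in \cite{HZZ23}. This follows from Duhamel's formula, since $u\otimes u$ is continuous in $L^1$ and $1+\frac12+\frac3{31}<2$.
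\end{remark}

\subsection{Ideas of the proofs}

For Theorem~\ref{th:flow} we run the convex integration on equations rather than on solutions. Each iterate is a well-posed autonomous equation $\dif u=(\Delta u+F_q(u))\dif t+\dif\omega$ with a finite dimensional Lipschitz drift, so it generates a flow. The Reynolds error $F_q(u)+\cN(u)$ is a function of the state. The next drift contains a feedback force which makes the high modes relax to an oscillatory field, determined by the low modes, whose stress cancels this error. The use of auxiliary modes to steer the others through the nonlinearity goes back to the control theory of Agrachev and Sarychev \cite{AS05} and Shirikyan \cite{Sh06}.

An autonomous construction needs building blocks which do not depend on time, and this rules out intermittent jets. We use the logarithmic Mikado flows discovered by Zhao \cite{Z26} for the stationary problem, which refine the Mikado flows of \cite{DS17}. The increments of our iteration are not summable in the supremum norm for general data in $L^2$. However, the large part of each increment lives on its own range of time scales, and these ranges have bounded overlap. A similar observation is used in \cite{HZZ23}.

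For Theorem~\ref{th:energy} we first glue convex combinations of Galerkin solutions into an adapted subsolution. Weak limits of approximations serve as subsolutions also in \cite{SW12,GL26}, and in the recent construction of admissible Euler solutions by Demmel and Wiedemann \cite{DW26}. As in \cite{CZZ25}, the room for perturbations comes from the dissipation. We then fill the energy gap by an adapted convex integration in the spirit of \cite{BFH20,HZZ22}, and restart at stopping times as in \cite{HZZ23}.

\medskip\noindent{\bf Organization of the paper.}
Section~\ref{s:not} fixes the notation and states two lemmas on the building blocks, which are proved in Appendix~\ref{s:app}. The flows are constructed in Section~\ref{s:flow}. Theorems~\ref{th:flow} and~\ref{th:leray} and Corollaries~\ref{c:markov} and~\ref{c:det} are proved in Section~\ref{s:markov}. Section~\ref{s:energy} contains the proof of Theorem~\ref{th:energy} and Corollary~\ref{c:decr}.

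\section{Notations}\label{s:not}

\subsection{Function spaces}

The torus $\T^3=(\R/2\pi\mathbb Z)^3$ carries the normalized Lebesgue measure, and $\Leray$ is the projection onto mean and divergence free fields. We write $\|u\|_{H^s}=\|(-\Delta)^{s/2}u\|$, $H_K=\Pi_KH$ and $\Pi_K^\perp=\mathrm{Id}-\Pi_K$. Matrices carry the Frobenius norm.

Reynolds errors are measured in the separable Banach space
\[
X=\{\Leray\dv R:R\in L^1(\T^3;\R^{3\times3}_{\rm sym})\},\qquad \|f\|_X=\inf\{\|R\|_{L^1}:\Leray\dv R=f\},
\]
which embeds into $H^{-3}$. Put $\cN(u,v)=\frac12\Leray\dv(u\otimes v+v\otimes u)$. Then
\begin{equation}\label{eq:bil}
\|\cN(u,v)\|_X\le\big\||u||v|\big\|_{L^1},\qquad \|\cN(u)-\cN(v)\|_X\le\|u-v\|\,\|u+v\|.
\end{equation}
If a Fourier symbol is smooth off the origin and homogeneous of degree $-1$, its piece at frequency $2^i$ has a kernel of $L^1$ norm $O(2^{-i})$. The usual symmetric inverse divergence \cite{BV19} is such a multiplier. Hence
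\begin{equation}\label{eq:inv}
\|\Leray f\|_X\lesssim\|f\|_{H^{-1}},\qquad \|\Leray f\|_X\lesssim\lambda^{-1}\|f\|_{L^1}\quad\text{if $\hat f(k)=0$ for $|k|<\lambda$, where $\lambda\ge1$}.
\end{equation}

We give $X\times\R$ the norm $\|f\|_X+|\kappa|$ and set $\Lambda(R)=(\Leray\dv R,\int\tr R)$. Let $\cC$ be the closure of $\{\Lambda(R):R\in L^1,\ R\ge0\}$. It is a convex cone, and
\begin{equation}\label{eq:cone}
\{(f,\kappa):\kappa\ge5\|f\|_X\}\subset\cC\subset\{(f,\kappa):\kappa\ge\|f\|_X\}.
\end{equation}
For the first inclusion, add $(|R|+\mathrm{const})\,\mathrm{Id}$ to a stress $R$ representing $f$. For the second, use $|R|\le\tr R$ for $R\geq0$.

\subsection{Probabilistic elements}

We work on a filtered probability space $(\Omega,\cF,(\cF_t),\bP)$ satisfying the usual conditions, on which $B$ is an $(\cF_t)$-Wiener process and $u_0$ is $\cF_0$-measurable. Our solutions are adapted to any such filtration. Taking the one generated by $u_0$ and $B$ shows that they are probabilistically strong. By Kolmogorov's criterion, $B\in\Omega_\alpha$ a.s.\ and $[B]_1$ has all moments.

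For $x\in H$ and $\omega\in\Omega_\alpha$, the solution of \eqref{eq:ns} without the term $\cN$ is
\[
\zeta(t)=e^{t\Delta}x+z(t),\qquad z(t)=e^{t\Delta}\omega(t)-\int_0^t\Delta e^{(t-s)\Delta}\big(\omega(t)-\omega(s)\big)\dif s.
\]
The bound $\|(-\Delta)^\beta e^{r\Delta}\|_{H\to H}\lesssim r^{-\beta}e^{-r/2}$ gives $\|z(t)\|_{H^\alpha}\lesssim[\omega]_t$. Therefore $\zeta$ is continuous in $H$, and for $K\geq1$
\begin{equation}\label{eq:tail}
\|\zeta(t)\|\lesssim e^{-t}\|x\|+[\omega]_t,\qquad \|\Pi_K^\perp\zeta(t)\|\lesssim e^{-K^2t}\|\Pi_K^\perp x\|+K^{-\alpha}[\omega]_t.
\end{equation}
We shall use the sets $D_M=\{(t,x,\omega):t+\|x\|+[\omega]_t\le M\}$. If $(t,x,\omega)\in D_M$, then $(s,x,\omega)\in D_M$ for all $s\le t$.

\subsection{Building blocks}

A tensor is \emph{simple} if it equals $a^2\xi\otimes\xi$, with $a$ a real trigonometric polynomial and $\xi\in\mathbb S^2\cap\mathbb Q^3$.

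\begin{lemma}\label{l:dec}
Let $\cK$ be a compact subset of a Banach space $E$, let $\Phi:\cK\to\cC$ be continuous and let $\eps>0$. There are simple tensors $R_1,\dots,R_J$ and a bounded Lipschitz map $c:E\to\R^J$ such that $\|\Lambda(\sum_jc_j(p)^2R_j)-\Phi(p)\|_{X\times\R}\le\eps$ for all $p\in\cK$.
\end{lemma}

\begin{lemma}\label{l:mik}
Let $R_1,\dots,R_J$ be simple tensors. There is $K_*\in\N$ such that $\Leray\dv R_j\in H_{K_*}$ and the following holds. For every $\lambda\ge1$ there are trigonometric polynomials $W_1,\dots,W_J\in H$ with $\Pi_\lambda W_j=0$ such that, for all $c\in\R^J$, $t\geq0$ and $w=\sum_jc_jW_j$,
\begin{align}
\|w\|_{L^1}+\|\Delta w\|_X&\le\lambda^{-1}|c|,\label{eq:W1}\\
\big\|(\cN(w),\|w\|^2)-\Lambda\big(\textstyle\sum_jc_j^2R_j\big)\big\|_{X\times\R}&\le\lambda^{-1}|c|^2,\label{eq:W2}\\
\dist_X\big(\cN(w-e^{t\Delta}w),H_{K_*}\big)&\le\lambda^{-1}|c|^2.\label{eq:W3}
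\end{align}
\end{lemma}

\section{Construction of continuous flows}\label{s:flow}

A \emph{drift of order $K\in\N$} is a bounded Lipschitz map $F:H\to H_K$ with $F=F\circ\Pi_K$. Let $\varphi^F(\cdot,x,\omega)$ be the unique continuous solution of
\begin{equation}\label{eq:mild}
u(t)=\zeta(t)+\int_0^te^{(t-s)\Delta}F(u(s))\dif s.
\end{equation}
Here $\Pi_Ku$ solves a finite dimensional Lipschitz equation with additive forcing, and $\Pi_K^\perp u=\Pi_K^\perp\zeta$. Hence $\varphi^F$ is a flow, and $\|\varphi^F-\zeta\|\le\sup\|F\|$. Its trajectories solve \eqref{eq:ns} up to the error $\int_0^t(F(u)+\cN(u))\dif s$. The aim of this section is the following result.

\begin{theorem}\label{th:precise}
For every drift $F$, every $M\ge1$ and $\eps\in(0,1)$, there is a Navier--Stokes flow $\varphi$ which satisfies {\rm(i)} and {\rm(ii)} of Theorem~\ref{th:flow} and $\|\varphi-\varphi^F\|_{H^{-1}}\le\eps$ on $D_M$.
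\end{theorem}

It is obtained by iterating the next proposition. The order of the quantifiers matters: $\Gamma$ does not depend on $M$.

\begin{proposition}\label{p:it}
Let $F$ be a drift of order $K$, let $\rho\ge1$ and $\delta\in(0,1)$. There is $\Gamma\ge1$ such that for every $M\ge1$ there is a drift $F'$ of order $K'\ge2K$ with the following properties. Consider the functions of $(t,x,\omega)$
\[
u=\varphi^F,\quad u'=\varphi^{F'},\quad e=\|F(u)+\cN(u)\|_X,\quad e'=\|F'(u')+\cN(u')\|_X,\quad\eta=\|\Pi_K^\perp\zeta\|.
\]
Then, everywhere,
\begin{equation}\label{eq:a}
\|u'-\zeta\|\le\Gamma,\qquad e'\le\Gamma+\|u'\|^2.
\end{equation}
On $D_M$ we have, with a universal constant $C$,
\begin{align}
\|u'-u\|_{H^{-1}}&\le\delta,\label{eq:b}\\
\|u'-u\|&\le\delta+4\min(1,K'^2t)\,\big(e+\eta\|u\|\big)^{1/2},\label{eq:c}\\
e'&\le\delta+C\eta\big(\|u\|+\|u'\|\big)+e\,\mathbf 1_{\{\|u\|>\rho\}}.\label{eq:d}
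\end{align}
\end{proposition}

We postpone its proof to Section~\ref{s:it}.

\begin{proof}[Proof of Theorem~\ref{th:precise}]
Implicit constants in this proof depend only on $\alpha$. Let $F_0=F$, of order $K_0$. Choose $\Gamma_0\ge1$ such that \eqref{eq:a} holds for $F_0$, and put $M_0=M$ and $\delta_q=\eps4^{-q-1}$. Given $F_q$ of order $K_q$ and $M_q$, let $u_q,e_q,\eta_q$ be the associated functions and put $\rho_q=1+\sup_{D_{M_q}}\|u_q\|<\infty$. Proposition~\ref{p:it}, applied to $F_q,\rho_q,\delta_q$, gives a constant $\Gamma_{q+1}$. We then take
\[
M_{q+1}=\max(2M_q,\Gamma_{q+1}^2)
\]
and let $F_{q+1}$ be the drift for which \eqref{eq:b}--\eqref{eq:d} hold on $D_{M_{q+1}}$.

\emph{Uniform bound.} Fix $(t,x,\omega)$. Let $m=t+\|x\|+[\omega]_t$ and let $n\ge0$ be the least integer with $m\le M_{n+1}$. If $n\ge1$, then $m>M_n\ge\Gamma_n^2$. So in any case \eqref{eq:a} gives
\[
\|u_n\|\le a,\qquad e_n\le2a^2,\qquad\text{where }a=\|\zeta\|+\Gamma_0+\sqrt m.
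\]
The estimates \eqref{eq:c} and \eqref{eq:d} apply at all steps $q\ge n$, and $\eta_q\le a$. We obtain successively $\|u_{n+1}\|\lesssim a$, $e_{n+1}\lesssim a^2$ and $\|u_{n+2}\|\lesssim a$. For $q\ge n+1$ we have $m\le M_q$, so that $\|u_q\|\le\rho_q$ and
\begin{equation}\label{eq:eq}
e_{q+1}\lesssim4^{-q}+\eta_q\big(\|u_q\|+\|u_{q+1}\|\big).
\end{equation}
We insert this in \eqref{eq:c} and use $\eta_q\le\eta_{q-1}$. For $q\ge n+2$ this yields
\begin{equation}\label{eq:inc}
\|u_{q+1}-u_q\|\lesssim2^{-q}+b_q\big(\|u_{q-1}\|+\|u_q\|\big)^{1/2},\qquad b_q=\min(1,K_{q+1}^2t)\,\eta_{q-1}^{1/2}.
\end{equation}

Put $\beta_l=e^{-K_l^2t/2}\|\Pi_{K_l}^\perp x\|+K_l^{-\alpha}[\omega]_t$. By \eqref{eq:tail} and $K_{q+1}\ge2K_q$,
\[
\eta_{q-1}^{1/2}\lesssim\beta_l^{1/2}\big(e^{-K_{q-1}^2t/4}+2^{-\alpha(q-1-l)/2}\big),\qquad q>l.
\]
Moreover,
\[
\sum_{q\ge1}\min(1,K_{q+1}^2t)\,e^{-K_{q-1}^2t/4}\lesssim1.
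\]
Indeed, the terms with $K_{q+1}^2t\le1$ and those with $K_{q-1}^2t\ge1$ are dominated by geometric series, and at most two terms are of neither kind. Consequently
\begin{equation}\label{eq:sum}
\sum_{q>l}b_q\lesssim\beta_l^{1/2},\qquad l\geq0.
\end{equation}
By \eqref{eq:inc} and \eqref{eq:sum}, the numbers $A_p=\max_{n\le q\le p}\|u_q\|$ satisfy $A_p\lesssim a+\beta_0^{1/2}A_p^{1/2}$. Hence
\begin{equation}\label{eq:A}
A:=\sup_{q\ge n}\|u_q\|\lesssim a+\beta_0\lesssim e^{-t/2}\|x\|+[\omega]_t+\Gamma_0+\sqrt m.
\end{equation}

\emph{Convergence.} For $l\ge n+1$, \eqref{eq:eq}--\eqref{eq:sum} give
\[
\sup_{q>l}\|u_q-u_{l+1}\|\lesssim2^{-l}+(A\beta_l)^{1/2},\qquad e_{l+1}\lesssim4^{-l}+A\beta_l.
\]
On any set $D_{M'}$, both $n$ and $A$ are bounded. Thus $u_q$ converges to a map $\varphi$ and $e_q\to0$, uniformly on every subset of $D_{M'}$ on which $\beta_l\to0$ uniformly. This is the case when $x$ ranges in a compact set, and also when $t$ is bounded away from zero.

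The first case covers every convergent sequence of triples $(t,x,\omega)$, so $\varphi$ is continuous. It also allows us to pass to the limit in the equation, so $\varphi$ solves \eqref{eq:ns}. Property (F2) is stable under pointwise limits. For fixed $s,x,\omega$ the sequence $u_q(s,x,\omega)$ converges, hence lies in a compact set. We may therefore let $q\to\infty$ in
\[
u_q(s+t,x,\omega)=u_q\big(t,u_q(s,x,\omega),\theta_s\omega\big),
\]
which proves (F3). The second case gives (ii), because for $t>0$ each $u_q(t,\cdot,\cdot)$ maps the set $\{\|x\|+[\omega]_t\le M'\}$ into a bounded subset of $H^\alpha$. Summing \eqref{eq:b} gives $\|\varphi-\varphi^F\|_{H^{-1}}\le\eps$ on $D_M$.

\emph{Dissipativity.} By \eqref{eq:A} and Young's inequality, there are $T\in\N$ and $C_1>0$ with
\[
\|\varphi(T,x,\omega)\|\le\tfrac12\|x\|+C_1(1+[\omega]_T),\qquad \|\varphi(t,x,\omega)\|\le C_1(1+\|x\|+[\omega]_t)\quad\text{for }t\le T.
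\]
We iterate by means of (F3) and use $[\omega]_t\le\sum_{0\le i<t}[\theta_i\omega]_1$. This gives (i) with $c=T^{-1}\log2$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:it}}\label{s:it}

\subsubsection{Choice of amplitudes}

For $v\in H_K$ put $\cE(v)=F(v)+\cN(v)$, and let $\eps=\delta^2/4$. By \eqref{eq:cone}, Lemma~\ref{l:dec} applies to $\Phi(v)=(-\cE(v),5\|\cE(v)\|_X)$ on the ball of radius $\rho+2$ in $H_K$. We multiply the resulting amplitudes by $\chi(v)=\min(1,(\rho+2-\|v\|)_+)$. This produces a bounded Lipschitz map $c:H_K\to\R^J$ and simple tensors $R_j$ such that $R(v)=\sum_jc_j(v)^2R_j$ and $g(v)=\Leray\dv R(v)$ satisfy
\begin{equation}\label{eq:g}
\|g(v)+\chi(v)^2\cE(v)\|_X\le\eps,\qquad\int\tr R(v)\le5\|\cE(v)\|_X+\eps,\qquad v\in H_K.
\end{equation}
Take $K_*$ from Lemma~\ref{l:mik}, enlarged so that $K_*\ge K$. Let $Q$ be the convolution with a product of three de la Vall\'ee Poussin kernels, chosen so that $Q=\mathrm{Id}$ on $H_{K_*}$, $QX\subset H_{4K_*}$ and $\|Q\|_{X\to X}\le27$. Put
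\[
r=1+\sum_j\sup|c_j|\,\Big(1+\int\tr R_j\Big)^{1/2}.
\]
The only parameter still free is the frequency $\lambda\ge4K_*$.

\subsubsection{Construction of $F'$}

Let $W_j$ be given by Lemma~\ref{l:mik}, and let $K'\ge\lambda$ be an integer with $W_j\in H_{K'}$ for all $j$. Put $w(v)=\sum_jc_j(v)W_j$. By \eqref{eq:W2} we have $\sum_j\sup|c_j|\,\|W_j\|\le r$. Let $\pi$ be the $1$-Lipschitz radial retraction of $H$ onto its ball of radius $r$. For $y\in H$ define
\[
\Theta(y)=\pi\big(\Pi_\lambda^\perp\Pi_{K'}y\big),\qquad h(y)=g(\Pi_Ky)-Q\cN(\Theta(y)),
\]
\begin{equation}\label{eq:F'}
F'(y)=F(y)+h(y)-\Delta w(\Pi_Ky).
\end{equation}
This is a drift of order $K'\geq 2K$. The last term in \eqref{eq:F'} drives the high modes towards $w$. The term $h$ corrects the stress until they have arrived. It takes values in $H_{4K_*}$ and is bounded independently of $\lambda$.

From now on $v=\Pi_Ku'$. By \eqref{eq:mild},
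\begin{equation}\label{eq:u'}
u'(t)=\zeta(t)+\int_0^te^{(t-s)\Delta}(F+h)(u'(s))\dif s+\tilde w(t),\qquad\tilde w(t)=-\int_0^t\Delta e^{(t-s)\Delta}w(v(s))\dif s.
\end{equation}
The field $\tilde w(t)$ is the sum over $j$ of the Fourier multipliers with symbols
\begin{equation}\label{eq:symb}
\int_0^tc_j(v(s))\,|k|^2e^{-(t-s)|k|^2}\dif s
\end{equation}
applied to $W_j$. These symbols are bounded by $\sup|c_j|$, so $\|\tilde w\|\le r$. Hence $\|u'-\zeta\|\le\sup\|F+h\|+r$. Also $\|F'\|_X\lesssim\sup\|F+h\|+\sup|c|$ by \eqref{eq:inv} and \eqref{eq:W1}. This proves \eqref{eq:a} with a constant $\Gamma$ independent of $\lambda$.

\subsubsection{Estimates for $u'-u$}

Now fix $M$. Below, $o(1)$ denotes quantities which tend to zero as $\lambda\to\infty$ uniformly on $D_M$, in the norm of $H$ if they are vectors. Constants $C'$ may depend on all the data but not on $\lambda$. Note that $\|u\|+\|u'\|\le C'$ on $D_M$.

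We have $v(t)=\Pi_Kx+\int_0^t(\Delta v+\Pi_K(F+h)(u'))\dif s+\Pi_K\omega(t)$. Thus $\|v(t)-v(s)\|\le C'(t-s)^\alpha$ for $s\le t$, and \eqref{eq:symb} differs from $c_j(v(t))(1-e^{-t|k|^2})$ by at most $C'|k|^{-2\alpha}$. Since $\Pi_\lambda W_j=0$, it follows that
\[
\tilde w=\bar w+o(1),\qquad\text{where }\bar w(t)=(1-e^{t\Delta})\,w(v(t)).
\]
By \eqref{eq:u'}, $\Pi_\lambda^\perp\Pi_{K'}u'=\Pi_\lambda^\perp\Pi_{K'}\zeta+\tilde w$. As $\|\bar w\|\le r$, we have $\pi(\bar w)=\bar w$, and therefore
\begin{equation}\label{eq:Theta}
\|\Theta(u')-\bar w\|\le\|\Pi_\lambda^\perp\zeta\|+o(1)\le\eta+o(1).
\end{equation}
The first inequality and \eqref{eq:tail} show that $\|\Theta(u')-w(v)\|\le C'e^{-\lambda^2t}+o(1)$. Since $Qg=g$,
\[
h(u')=Q\big[g(v)-\cN(w(v))\big]+Q\big[\cN(w(v))-\cN(\Theta(u'))\big].
\]
So \eqref{eq:W2} and \eqref{eq:bil} give $\|h(u')\|\le C'e^{-\lambda^2t}+o(1)$, whence $\int_0^t\|h(u')\|\dif s=o(1)$.

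The difference $d=u'-\tilde w-u$ satisfies
\[
d(t)=\int_0^te^{(t-s)\Delta}\big[F(u+d)-F(u)+h(u')\big]\dif s,
\]
because $\Pi_K\tilde w=0$. By Gronwall's lemma $d=o(1)$, that is,
\begin{equation}\label{eq:main}
u'=u+\bar w+o(1).
\end{equation}
As $\|\bar w\|_{H^{-1}}\le r/\lambda$, this proves \eqref{eq:b} for large $\lambda$.

Next, \eqref{eq:main} gives $v=\Pi_Ku+o(1)$, while $\Pi_K^\perp u=\Pi_K^\perp\zeta$. Hence
\begin{equation}\label{eq:v}
\eta\le\|u\|,\qquad\|u-v\|\le\eta+o(1),\qquad\|\cE(v)\|_X\le e+2\eta\|u\|+o(1).
\end{equation}
By \eqref{eq:W2} and \eqref{eq:g}, we get $\|w(v)\|^2\le5e+10\eta\|u\|+\eps+o(1)$. Moreover $\|\bar w\|\le\min(1,K'^2t)\|w(v)\|$, since $w(v)\in H_{K'}$. Together with \eqref{eq:main} and $\sqrt\eps=\delta/2$, this proves \eqref{eq:c} for large $\lambda$.

\subsubsection{Estimate for the new error}

Expanding $\cN(v+\bar w)$, we find
\begin{align*}
F'(u')+\cN(u')={}&\big[\cE(v)+g(v)\big]+\big[\cN(u')-\cN(v+\bar w)\big]+Q\big[\cN(\bar w)-\cN(\Theta(u'))\big]\\
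&+\big[2\cN(v,\bar w)-\Delta w(v)+(1-Q)\cN(\bar w)\big].
\end{align*}
We estimate the four terms in $X$. If $\|u\|\le\rho$, then $\chi(v)=1$ for large $\lambda$. So by \eqref{eq:g} and \eqref{eq:v} the first term is at most
\[
\eps+e\,\mathbf 1_{\{\|u\|>\rho\}}+2\eta\|u\|+o(1).
\]
By \eqref{eq:bil}, \eqref{eq:main} and \eqref{eq:v}, the second is at most $\eta(2\|u'\|+\eta)+o(1)$. By \eqref{eq:Theta}, the third is at most $27\eta(2\|\bar w\|+\eta)+o(1)$, and here $\|\bar w\|\le\|u\|+\|u'\|+o(1)$. The fourth is $o(1)$. Indeed,
\[
\|\cN(v,\bar w)\|_X\le2\|v\|_{L^\infty}\|w(v)\|_{L^1}\le C'\|w(v)\|_{L^1},
\]
so that \eqref{eq:W1} controls its first two summands, and \eqref{eq:W3} controls the last one because $1-Q$ vanishes on $H_{K_*}$. Since $\eta\le\|u\|$, \eqref{eq:d} follows for large $\lambda$. This completes the proof of Proposition~\ref{p:it}.\qed

\section{Non-unique Feller selections}\label{s:markov}

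\subsection{Flows and Markov solutions}

\begin{proof}[Proof of Theorem~\ref{th:flow} and Corollary~\ref{c:det}]
Fix a unit vector $h_0\in H_1$. For the constant drift $F=jh_0$ we have $\varphi^F=\zeta+j(1-e^{-t})h_0$. Let $\varphi^j$ be given by Theorem~\ref{th:precise} with this drift, $M=j$ and $\eps=1/2$. Every triple lies in $D_j$ for large $j$, and so
\begin{equation}\label{eq:infty}
\langle\varphi^j(t,x,\omega),h_0\rangle\to\infty\quad\text{as }j\to\infty,\qquad\text{for all }t>0,\ x\in H,\ \omega\in\Omega_\alpha.
\end{equation}
This proves the theorem. The corollary is the case $\omega=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:markov}]
The process $u$ is continuous by (F1) and adapted by (F2). The moment bound follows from (i), Minkowski's inequality and the stationarity of the increments of $B$. For a finite stopping time $\tau$, (F3) gives $u(\tau+\cdot)=\varphi(\cdot,u(\tau),\theta_\tau B)$, and $\theta_\tau B$ is a copy of $B$ independent of $\cF_\tau$. This is the strong Markov property, with semigroup $P_t\Psi(x)=\bE\,\Psi(\varphi(t,x,B))$. The semigroup is Feller by (F1) and dominated convergence.

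Take $u_0=0$ and write $u(t+1)=\varphi(1,u(t),\theta_tB)$. The expectation of $\|u(t)\|+[\theta_tB]_1$ is bounded in $t$. By (ii), the laws of $u(t)$, $t\ge1$, are therefore tight in $H$, and the Krylov--Bogoliubov theorem gives an invariant measure. Finally, for any $u_0$, \eqref{eq:infty} shows that the laws of $\varphi^j(1,u_0,B)$, $j\in\N$, are not tight. Hence infinitely many of them are distinct.
\end{proof}

\subsection{Leray--Hopf solutions do not form a flow}

We use two published results. The first is \cite[Theorem 1.1]{ABC23}, together with the description of the solutions in Sections 1 and 3 of that paper. There are $T>0$, a force $f(t,y)=t^{-3/2}\bar F(y/\sqrt t)$ with $\bar F$ smooth and compactly supported, and two distinct Leray--Hopf solutions $u^1,u^2$ on $(0,T)\times\T^3$ with force $f$ and zero initial datum. One of them is self-similar and compactly supported, so $f$ and both solutions have zero mean. For each $s>0$, both belong to a Serrin class $L^r(s,T;L^p)$ with $2/r+3/p\le1$ and $p>3$.

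The second is the classical theory of Serrin's class \cite[Chapter V.1]{So01}. For a force in $L^1_tL^2$, a Leray--Hopf solution in this class satisfies the energy equality and is the only Leray--Hopf solution with its data.

\begin{proof}[Proof of Theorem~\ref{th:leray}]
Suppose that $\varphi$ is such a flow. Extend $f$ by zero after $T$ and let $\omega(t)=\int_0^t\Leray f\dif s$. Since $\|f(t)\|\lesssim t^{-3/4}$ and $\alpha<1/4$, we have $\dot\omega\in L^{1/(1-\alpha)}(0,\infty;H)$. By H\"older's inequality and the continuity of translations in this space, $\omega\in\Omega_\alpha$ and $\theta_s\omega\to\omega$ in $\Omega_\alpha$ as $s\to0$. For $s>0$, weak--strong uniqueness gives
\[
\varphi(t,u^i(s),\theta_s\omega)=u^i(s+t),\qquad s+t<T,\quad i=1,2.
\]
The energy inequality implies that $u^i(s)\to0$ in $H$ as $s\to0$. By (F1), we obtain $u^1(t)=\varphi(t,0,\omega)=u^2(t)$ for all $t\in(0,T)$, a contradiction.
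\end{proof}

This argument uses joint continuity in $(x,\omega)$. It does not exclude a Leray--Hopf selection on $\T^3$ which is continuous in $x$ alone for almost every Brownian path.

\section{Construction of solutions with an energy balance}\label{s:energy}

Fix $N$ and $\mu$, and assume that $G\ne0$ or $u_0\ne0$ a.s. The quadratic form $\cQ(u)=\mu(\cD_N(u)-\|u\|^2)$ is non-negative and depends only on $\Pi_Nu$. For a progressively measurable process $u$ with square integrable paths, define
\[
\sE[u](t)=e^{-2\mu t}\|u_0\|^2+\int_0^te^{-2\mu(t-s)}\Big(\big(C_G-2\cQ(u)\big)\dif s+2\langle u,\mathrm dB\rangle\Big).
\]
For continuous $u$ with $u(0)=u_0$, the balance \eqref{eq:balance} is equivalent to $\|u\|^2=\sE[u]$.

\begin{definition}
A \emph{subsolution} is a continuous adapted process $(u,f)$ on $[0,1]$, with values in $H\times X$, such that $f(0)=0$ and
\begin{equation}\label{eq:sub}
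u(t)=u_0+\int_0^t\big(\Delta u-\cN(u)-f\big)\dif s+B(t).
\end{equation}
Its \emph{energy gap} is $\kappa=\sE[u]-\|u\|^2$. It is \emph{strict} on an event $A$ if, on $A$, we have $(f,\kappa)(t)\in\Int\cC$ for all $t\in(0,1]$.
\end{definition}

By \eqref{eq:cone}, strictness implies $\|f\|_X\le\kappa$. The next two propositions start the iteration and carry it on.

\begin{proposition}\label{p:start}
Let $\|u_0\|$ be bounded by a constant and let $\eps>0$. There is a subsolution which is strict on an event of probability at least $1-\eps$.
\end{proposition}

\begin{proposition}\label{p:step}
Let $(u,f)$ be a subsolution which is strict on $A$, and let $\delta,\eps>0$. There are a subsolution $(u',f')$ and an event $A'\subset A$ with $\bP(A\setminus A')\le\eps$ such that, on $A'$, $(u',f')$ is strict and
\[
\kappa'\le\delta,\qquad\|u'-u\|^2\le\kappa+\delta\qquad\text{on }[0,1].
\]
\end{proposition}

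\begin{proof}[Proof of Theorem~\ref{th:energy} and Corollary~\ref{c:decr}]
We first claim that for every $\eps>0$ there are a stopping time $\tau\le1$ with $\bP(\tau<1)\le3\eps$ and a continuous adapted process which solves \eqref{eq:sns} and \eqref{eq:balance} on $[0,\tau]$. We may assume that $u_0$ is bounded, at the price of one $\eps$. Indeed, we can retract $u_0$ radially onto a large ball, and put $\tau=0$ and $u=u_0$ on the $\cF_0$-measurable event where this changes $u_0$.

Start from the subsolution of Proposition~\ref{p:start}. For $q\ge1$, obtain $(u^{(q)},f^{(q)})$ from its predecessor by Proposition~\ref{p:step}, with parameters $4^{-q}$ and $\eps2^{-q}$. With probability at least $1-2\eps$,
\begin{equation}\label{eq:good}
\|f^{(q)}\|_X+|\kappa^{(q)}|+\|u^{(q+1)}-u^{(q)}\|^2\le4^{1-q}\qquad\text{for all }q\ge1
\end{equation}
holds throughout $[0,1]$. Let $\tau$ be the infimum of the times at which \eqref{eq:good} fails, with $\tau=1$ if there are none. It is a stopping time, as the filtration is right continuous. The left hand side of \eqref{eq:good} is continuous and vanishes at $t=0$, so \eqref{eq:good} holds on $[0,\tau]$. Thus $u^{(q)}(\cdot\wedge\tau)$ converges uniformly to a continuous adapted process $u$. On $[0,\tau]$ this process solves \eqref{eq:sns}, and $\sE[u^{(q)}]\to\sE[u]$ uniformly in probability. Hence $\|u\|^2=\sE[u]$ on $[0,\tau]$, which proves the claim.

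Let $\sigma_0=0$, and suppose that the solution is constructed up to a bounded stopping time $\sigma_i$. We apply the claim with $\eps=2^{-i}$, the filtration $(\cF_{\sigma_i+t})_{t\ge0}$, the Wiener process $\theta_{\sigma_i}B$ and the datum $u(\sigma_i)$. If $G=0$, this datum is non-zero, because \eqref{eq:balance} gives $\|u(t)\|^2\ge e^{-2N^2t}\|u_0\|^2$. We obtain a stopping time $\tau_i$ of the shifted filtration. Then $\sigma_{i+1}=\sigma_i+\tau_i$ is an $(\cF_t)$-stopping time, and the concatenated process is continuous and adapted, as in the proof of \cite[Theorem~1.1]{HZZ23}. By the Borel--Cantelli lemma, a.s.\ $\tau_i=1$ for all large $i$. So $\sigma_i\to\infty$ and the solution is global.

If one solution satisfies \eqref{eq:balance} for two values of $\mu$, then it vanishes identically. This forces $u_0=0$ and $G=0$, which is excluded. Finally, for $G=0$ and deterministic $u_0\neq0$ we take a one point probability space. Then $\frac{\mathrm d}{\mathrm dt}\|u\|^2=-2\mu\cD_N(u)$ is continuous and negative.
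\end{proof}

\subsection{Proof of Proposition~\ref{p:start}}

Write $\tn u_T^2=\bE\int_0^T\|u\|^2\dif t$ and
\[
\sS[u](t)=2(1-\mu)\int_0^te^{-2\mu(t-s)}\|u\|^2\dif s.
\]
The map $u\mapsto(\sE-\sS)[u]$ is concave. By Doob's inequality, for $T\le1$,
\begin{equation}\label{eq:ES}
\bE\sup_{[0,T]}\big(|\sE[u]-\sE[\tilde u]|+|\sS[u]-\sS[\tilde u]|\big)\lesssim\tn{u-\tilde u}_T\big(1+\tn u_T+\tn{\tilde u}_T\big).
\end{equation}
Implicit constants in this proof may depend on $N$, $G$ and the bound for $u_0$.

\subsubsection{Averages of Galerkin solutions}

Let $u^n$ be the $H_n$-valued solution of
\[
\dif u^n=\big(\Delta u^n-\Pi_n\cN(u^n)\big)\dif t+\Pi_n\dif B,\qquad u^n(0)=\Pi_nu_0.
\]
It\^o's formula gives $\sup_n\bE\sup_{[0,1]}\|u^n\|^2<\infty$. Since $\|\nabla u\|^2\ge\mu\|u\|^2+\cQ(u)+(1-\mu)\|u\|^2$, it also gives
\[
\|u^n\|^2\le(\sE-\sS)[u^n].
\]
By weak compactness and Mazur's lemma, there are finite convex combinations $v^m=\sum_{n\ge2m}p_{m,n}u^n$, with deterministic weights, converging in $\tn\cdot_1$ to a progressively measurable process $v$.

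Let $J_m$ be the convolution with the product Fej\'er kernel of degree $m$. This kernel is a probability density with frequencies $|k|\le2m$. With $z$ as in Section~\ref{s:not} for $\omega=B$, put
\[
\bar v^m=J_mv^m,\qquad\tilde v^m=\bar v^m+(1-J_m)z,\qquad\Sigma^m=J_m\sum_np_{m,n}\,u^n\otimes u^n.
\]
As $J_m\Pi_n=J_m$ for $n\ge2m$, we have the exact equation
\begin{equation}\label{eq:vm}
\dif\tilde v^m=\big(\Delta\tilde v^m-\Leray\dv\Sigma^m\big)\dif t+\dif B,\qquad\tilde v^m(0)=J_mu_0.
\end{equation}
Jensen's inequality and concavity give
\begin{equation}\label{eq:Sig}
\Sigma^m\ge\bar v^m\otimes\bar v^m,\qquad\int\tr\Sigma^m=\sum_np_{m,n}\|u^n\|^2\le(\sE-\sS)[v^m].
\end{equation}

By \eqref{eq:vm}, the processes $\tilde v^m-B$ are bounded in $L^1(\Omega;Y)$, where
\[
Y=L^\infty(0,1;H)\cap\mathrm{Lip}([0,1];H^{-3}).
\]
They converge to $v-B$ in $\tn\cdot_1$, and $Y$ embeds compactly into $C([0,1];H^{-1})$. By Ehrling's lemma they also converge in $L^1(\Omega;C([0,1];H^{-1}))$. Passing to a continuous version of $v$, we conclude that
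\[
d_m:=\tn{v^m-v}_1+\tn{\tilde v^m-v}_1+\bE\sup_{[0,1]}\|\tilde v^m-v\|_{H^{-1}}+\Big(\bE\sup_{[0,1]}\|(1-J_m)z\|^2\Big)^{1/2}\to0.
\]
Moreover $v(0)=u_0$, and $v-B\in Y$ a.s.\ by Fatou's lemma. If $v$ vanishes on some interval $[0,t]$ with $t>0$, then $u_0=0$ and $B$ is Lipschitz in $H^{-3}$ on $[0,t]$. This has probability zero. Hence, a.s., $\sS[v]>0$ on $(0,1]$.

\subsubsection{Gluing in time}

Let $(\chi_k)_{k\ge0}$ be a smooth partition of unity on $(0,1]$, with $\chi_k$ supported in $(2^{-k-1},2^{-k+1})$ and $|\chi_k'|\lesssim2^k$. Let $\gamma_k\in(0,1)$ satisfy $\gamma_{k+1}\le\gamma_k/2$; these numbers are fixed below. Choose $m_k$ with $d_{m_k}\le\gamma_k$. On $(0,1]$ define
\[
(u,\bar u,\Sigma)=\sum_k\chi_k\,(\tilde v^{m_k},\bar v^{m_k},\Sigma^{m_k}),\qquad f=\Leray\dv(\Sigma-u\otimes u)-\sum_k\chi_k'\,(\tilde v^{m_k}-v).
\]
Since $\sum_k\chi_k'=0$, \eqref{eq:vm} shows that $\dif u=(\Delta u-\cN(u)-f)\dif t+\dif B$ on $(0,1]$. By \eqref{eq:Sig} and convexity, $\Sigma\ge\bar u\otimes\bar u$. Write
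\[
(f,\kappa)=\Lambda(\Sigma-\bar u\otimes\bar u)+(f_1,\kappa_1),\qquad f_1=\cN(\bar u)-\cN(u)-\sum_k\chi_k'\,(\tilde v^{m_k}-v).
\]
By \eqref{eq:Sig} we have $\kappa_1\ge\sS[v]-\kappa_2$, where
\[
\kappa_2=|\sE[u]-\sE[v]|+\sum_k\chi_k\big|(\sE-\sS)[v^{m_k}]-(\sE-\sS)[v]\big|+\big|\|\bar u\|^2-\|u\|^2\big|.
\]
On $I_k=[2^{-k-1},2^{-k}]$ only $\chi_k$ and $\chi_{k+1}$ are non-zero, and $\tn{u-v}_{2^{-k}}\le\sum_{i\ge k}\gamma_i\le2\gamma_k$. So \eqref{eq:bil}, \eqref{eq:inv}, \eqref{eq:ES} and the Cauchy--Schwarz inequality give
\[
\bE\sup_{I_k}\big(5\|f_1\|_X+\kappa_2\big)\le C\,2^k\gamma_k,
\]
with $C$ independent of $k$ and of the sequence $(\gamma_k)$.

Choose $s_k>0$ with $\bP(\min_{I_k}\sS[v]\le s_k)\le\eps2^{-k-2}$, and then $\gamma_k$ so small that $C2^k\gamma_k\le s_k\eps2^{-k-2}$. By Markov's inequality, outside an event of probability $\eps2^{-k-1}$ we have $\kappa_1>5\|f_1\|_X$ on $I_k$. By \eqref{eq:cone}, it then holds on $I_k$ that
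\[
(f,\kappa)\in\cC+\Int\cC\subset\Int\cC.
\]
Hence this inclusion holds on all of $(0,1]$ with probability at least $1-\eps$. By the Borel--Cantelli lemma, it holds a.s.\ for all sufficiently small $t>0$.

It remains to check continuity at $t=0$. Since $\sum_kd_{m_k}<\infty$, we have $u(t)\to u_0$ in $H^{-1}$ a.s. For small $t$,
\[
\|u(t)\|^2+\|f(t)\|_X\le\sE[u](t),
\]
and the right hand side tends to $\|u_0\|^2$. Therefore $u(t)\to u_0$ in $H$ and $f(t)\to0$ in $X$. With $u(0)=u_0$ and $f(0)=0$, the pair $(u,f)$ is the required subsolution.\qed

\subsection{Proof of Proposition~\ref{p:step}}

\subsubsection{Choice of amplitudes}

On $A$, the path of $(u,f,\kappa)$ lies in the Borel subset of the Polish space $C([0,1];H\times X\times\R)$ defined by $(f,\kappa)(0)=0$ and $(f,\kappa)(t)\in\Int\cC$ for $t>0$. By inner regularity, this subset contains a compact set $\cK$ such that the path belongs to $\cK$ on $A$, except on an event of probability $\eps/2$.

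Choose $t_0\in(0,1/2)$ and $\gamma\in(0,1)$ such that, along all paths in $\cK$, we have $\kappa\le\delta/2$ on $[0,2t_0]$ and $\gamma\kappa\le\delta/2$ on $[0,1]$. Let $\chi\in C^1([0,1])$ vanish on $[0,t_0]$ and satisfy $\chi^2\le1-\gamma$, with equality on $[2t_0,1]$. Then $(1-\chi^2)\kappa\le\delta/2$ along $\cK$. The values of $(1-\chi^2)(f,\kappa)$ along $\cK$ at times $t\ge t_0$ form a compact subset of $\Int\cC$. Fix $r\in(0,\delta/8)$ such that the closed $4r$-neighbourhood of this set lies in $\Int\cC$.

Apply Lemma~\ref{l:dec}, with accuracy $r$, to the identity map on the compact set of all values of $(f,\kappa)$ along $\cK$. With the resulting $c$ and $R_j$, put
\[
b(t)=\frac{\chi(t)}\ell\int_{t-\ell}^tc\big(f(s),\kappa(s)\big)\dif s\quad\text{for }t\geq t_0,\qquad b(t)=0\quad\text{for }t<t_0.
\]
Since $\cK$ is equicontinuous, we can fix $\ell\in(0,t_0)$ so small that, along $\cK$,
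\begin{equation}\label{eq:bR}
\big\|\Lambda\big(\textstyle\sum_jb_j^2R_j\big)-\chi^2(f,\kappa)\big\|_{X\times\R}\le2r.
\end{equation}
The process $b$ is adapted and $C^1$, and $|b|+|b'|$ is bounded by a deterministic constant.

\subsubsection{The perturbation}

Take $W_j$ from Lemma~\ref{l:mik} with $\lambda\ge N$, and define
\[
w=\sum_jb_jW_j,\qquad u'=u+w,\qquad f'=f-\cN(w)-2\cN(u,w)+\Delta w-\partial_tw.
\]
Then $(u',f')$ is a subsolution which agrees with $(u,f)$ on $[0,t_0]$. Since $\cQ(u')=\cQ(u)$,
\[
\kappa'=\kappa-\|w\|^2-2\langle u,w\rangle+2\int_0^te^{-2\mu(t-s)}\langle w,\mathrm dB\rangle.
\]
Let $\lambda\to\infty$. By \eqref{eq:W2}, $\|w\|$ stays bounded by a deterministic constant. By \eqref{eq:W1} and \eqref{eq:inv}, $\|w\|_{L^1}$, $\|\Delta w\|_X$ and $\|\partial_tw\|_X$ tend to zero uniformly. Along $\cK$ the values of $u$ lie in a compact subset of $H$, and for every $L\in\N$
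\[
\big\||u||w|\big\|_{L^1}\le\|\Pi_Lu\|_{L^\infty}\|w\|_{L^1}+\|\Pi_L^\perp u\|\,\|w\|.
\]
So $\cN(u,w)$ and $\langle u,w\rangle$ tend to zero uniformly along $\cK$. The stochastic integral tends to zero in probability, uniformly in time, since $G^*\Pi_\lambda^\perp\to0$ in operator norm.

Now take $\lambda$ large and remove a further event of probability $\eps/2$. On the remaining event $A'$, \eqref{eq:W2} and \eqref{eq:bR} give
\[
\big\|(f',\kappa')-(1-\chi^2)(f,\kappa)\big\|_{X\times\R}\le4r,\qquad\|w\|^2\le\kappa+3r\qquad\text{on }[0,1].
\]
By the choice of $r$, the subsolution $(u',f')$ is strict on $A'$ and $\kappa'\le\delta/2+4r\le\delta$.\qed

\appendix
\section{Logarithmic Mikado flows}\label{s:app}

\begin{proof}[Proof of Lemma~\ref{l:dec}]
Every non-negative $R\in L^1$ is an $L^1$-limit of finite sums of terms $s\mathbf 1_A\,\xi\otimes\xi$ with $s\geq0$ and $|\xi|=1$. Rational points are dense in $\mathbb S^2$, and $\sqrt s\,\mathbf 1_A$ is an $L^2$-limit of trigonometric polynomials. So the images under $\Lambda$ of finite sums of simple tensors are dense in $\cC$.

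Choose $r>0$ such that $\Phi$ varies by at most $\eps/2$ between points at distance at most $2r$. Cover $\cK$ by finitely many balls of radius $r$ with centres $p_i\in\cK$, and put
\[
\tilde\chi_i(p)=\min\big(1,(2-\|p-p_i\|_E/r)_+\big),\qquad\chi_i=\tilde\chi_i\big/\max\big(1,(\textstyle\sum_l\tilde\chi_l^2)^{1/2}\big).
\]
The $\chi_i$ are bounded and Lipschitz, and $\sum_i\chi_i^2=1$ on $\cK$. Approximate each $\Phi(p_i)$ within $\eps/2$ by the image of a finite sum of simple tensors, and give these tensors the amplitude $\chi_i$.
\end{proof}

The profile in the next proof is a periodic version of the logarithmic dipole of Zhao \cite{Z26}. It exploits the fact that $\partial_1\Delta^{-1}$ does not map $L^1(\T^2)$ to $L^2(\T^2)$.

\begin{proof}[Proof of Lemma~\ref{l:mik}]
Let $K_*\in\N$ be at least twice the largest frequency of the amplitudes of the $R_j$. We first treat one tensor $a^2\xi\otimes\xi$. Let $\sigma>2K_*$ be an integer. Implicit constants depend only on $a$ and $\xi$.

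\emph{The profile.} Let $\mathsf F_m$ be the product Fej\'er kernel on $\T^2$. Then $\|\mathsf F_m-1\|_{L^1}\le2$, whereas
\[
A_m^2:=\|\partial_1\Delta^{-1}(\mathsf F_m-1)\|_{L^2}^2=\sum_{l\in\mathbb Z^2\setminus\{0\}}\frac{l_1^2}{|l|^4}\,\hat{\mathsf F}_m(l)^2\to\infty.
\]
Put $\psi=(\mathsf F_m-1)/A_m$ and $\phi=\partial_1\Delta^{-1}\psi$. The operator $\partial_1\Delta^{-1}$ has order $-1$ and is bounded on $L^1$. So for large $m$ these mean free trigonometric polynomials satisfy
\[
\|\phi\|_{L^2}=1,\qquad\Delta\phi=\partial_1\psi,\qquad\|\phi\|_{L^1}+\|\psi\|_{L^1}\le\sigma^{-2}.
\]
A reflection taking $(0,0,1)$ to $\xi$ is a rational matrix. Hence there are non-zero orthogonal vectors $k_1,k_2\in\mathbb Z^3$ of equal length, both orthogonal to $\xi$. Define $\phi_\sigma(y)=\phi(\sigma k_1\cdot y,\sigma k_2\cdot y)$ on $\T^3$, and define $\psi_\sigma$ likewise. These functions have the same Lebesgue norms as $\phi$ and $\psi$. Their frequencies lie in $\sigma\mathbb Z^3\setminus\{0\}$, and
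\[
\xi\cdot\nabla\phi_\sigma=\xi\cdot\nabla\psi_\sigma=0,\qquad\Delta\phi_\sigma=\sigma k_1\cdot\nabla\psi_\sigma.
\]

\emph{The block.} Put
\[
W=\Leray(a\phi_\sigma\xi)=a\phi_\sigma\xi-\nabla\Delta^{-1}(\phi_\sigma\,\xi\cdot\nabla a).
\]
All frequencies of $W$ have size at least $\sigma/2$, and the second term is $O(\sigma^{-1})$ in $L^2$. Also $\int a^2\phi_\sigma^2=\int a^2$, because $\sigma>K_*$. Hence $\|W\|_{L^1}\lesssim\sigma^{-1}$ and $\|W\|^2=\int a^2+O(\sigma^{-1})$.

For the viscous term, write $\Delta(a\phi_\sigma)=\dv V+g$ with
\[
V=\sigma a\psi_\sigma k_1+2\phi_\sigma\nabla a,\qquad g=-\sigma\psi_\sigma\,k_1\cdot\nabla a-\phi_\sigma\Delta a.
\]
Then
\[
\Delta W=\Leray\dv(\xi\otimes V+V\otimes\xi)+\Leray\big(g\xi-(\xi\cdot\nabla)V\big).
\]
The derivative $\xi\cdot\nabla$ falls only on $a$. So $V$, $g$ and $(\xi\cdot\nabla)V$ are $O(\sigma^{-1})$ in $L^1$, and \eqref{eq:inv} gives $\|\Delta W\|_X\lesssim\sigma^{-1}$.

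Let a superscript $h\in\T^3$ denote translation by $h$. Write $\phi_\sigma^h\phi_\sigma^{h'}=m_{h,h'}+\Phi$, where $m_{h,h'}$ is the mean. Then $m_{0,0}=1$, $\|\Phi\|_{L^1}\le2$, $\xi\cdot\nabla\Phi=0$, and the frequencies of $\Phi$ lie in $\sigma\mathbb Z^3\setminus\{0\}$. Thus
\[
\dv\big(a^ha^{h'}\Phi\,\xi\otimes\xi\big)=\Phi\,\xi\,(\xi\cdot\nabla)(a^ha^{h'})
\]
is bounded in $L^1$ and has no frequencies below $\sigma/2$. By \eqref{eq:inv} and \eqref{eq:bil}, uniformly in $h,h'$,
\begin{equation}\label{eq:trans}
\big\|\cN(W^h,W^{h'})-m_{h,h'}\Leray\dv(a^ha^{h'}\xi\otimes\xi)\big\|_X\lesssim\sigma^{-1}.
\end{equation}
The subtracted term belongs to $H_{K_*}$. Taking $h=h'=0$ gives \eqref{eq:W2} for large $\sigma$. Finally, $W-e^{t\Delta}W=\int W^h\,\nu_t(\mathrm dh)$ for a signed measure $\nu_t$ of total variation at most $2$. Integrating \eqref{eq:trans} against $\nu_t\otimes\nu_t$ gives \eqref{eq:W3}. This proves the lemma for $J=1$.

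\emph{Several tensors.} Given $\lambda'\geq\lambda$, choose $W_1,\dots,W_J$ one after the other by the case $J=1$, with parameters at least $\lambda'$ and so large that
\[
\|W_j\|_{L^1}\max_{i<j}\|W_i\|_{L^\infty}\le1/\lambda'.
\]
For $i\ne j$, both $|\langle W_i,W_j\rangle|$ and $\|\cN(W_i^h,W_j^{h'})\|_X$ are then at most $1/\lambda'$, for all $h,h'$. Expanding $w=\sum_jc_jW_j$ gives \eqref{eq:W1}--\eqref{eq:W3} with $C_J/\lambda'$ in place of $1/\lambda$, where $C_J\geq1$ depends only on $J$. It remains to take $\lambda'=C_J\lambda$.
\end{proof}

\end{document}
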